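\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Frob}{Frob}
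\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\JL}{JL}
\DeclareMathOperator{\LL}{LL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}

\title{Scholze's functor on completed cohomology and local-global compatibility for definite quaternion algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that Scholze's $p$-adic Jacquet--Langlands functor, applied to the completed cohomology of modular curves, produces Serre's space of $p$-adic automorphic forms on the quaternion algebra ramified at $p$ and $\infty$. We prove an integral statement at non-Eisenstein maximal ideals, a statement for the eigenspace of any absolutely irreducible Galois representation at any prime $p$, and analogues over totally real fields. We deduce that when the Galois representation is absolutely irreducible at $p$, the quaternionic eigenspace is a sum of copies of Scholze's purely local representation, with the same multiplicity as for modular curves.
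\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

The goal of this paper is to identify the representations of a $p$-adic division algebra that occur in $p$-adic automorphic forms on a definite quaternion algebra. We begin with the problem and the reasons that the known compatibility theorem does not address it.

Let $\overline{B}$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and let $D=\overline{B}\otimes\Q_p$. Serre \cite{Ser96} showed that mod $p$ functions on $\overline{B}^\times\backslash(\overline{B}\otimes\BA_f)^\times$ carry the same systems of Hecke eigenvalues as mod $p$ modular forms. He also proposed the study of continuous $p$-adic functions on this set. Their completed Hecke algebra agrees with that of modular curves, by Howe \cite{How22}, following a result of Emerton \cite[\S3.3.2]{Eme14}. These results concern eigenvalues only. Each eigenspace is a Banach representation of $D^\times$, and it is expected \cite[\S1.3]{How22} to be essentially the representation furnished by the local correspondences of Knight and Scholze.

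To recall Scholze's result, let $F$ be a totally real field, $v\mid p$ a place of $F$, and $D$ the quaternion division algebra over $F_v$. For a smooth $p$-power torsion representation $\pi$ of $\GL_2(F_v)$, Scholze uses the Lubin--Tate tower to define a sheaf $\mathcal{F}_\pi$ on $\mathbb{P}^1$. The groups
\[
\cS^i(\pi):=H^i_{\text{\'et}}(\mathbb{P}^1_{\mathbb{C}_p},\mathcal{F}_\pi)
\]
carry commuting actions of $D^\times$ and of the absolute Galois group $G_v$ of $F_v$.

\begin{theorem}[{\cite[Theorem 6.2]{Sch18}}]\label{thm:scholze}
Let $C$ be a totally definite quaternion algebra over $F$ that is split at $v$. Let $C'$ be obtained by changing the invariants of $C$ at $v$ and at one infinite place, and let $X'$ denote the Shimura curves of $C'$. Then there is a $G_v\times D^\times$-equivariant isomorphism, natural in the level $K^v$ away from $v$,
\[
\cS^1\bigl(C^\infty(C^\times\backslash (C\otimes\BA_f)^\times/K^v,\Q_p/\Z_p)\bigr)\simeq\varinjlim_{U\subset D^\times}H^1(X'_{UK^v,\overline{F}},\Q_p/\Z_p).
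\]
\end{theorem}

This theorem comes from the uniformization of $X'$ at $v$, and its output is always the cohomology of a curve. Two things stand in the way of a similar description of a definite algebra ramified at $v$.
\begin{itemize}
\item The Shimura variety of such an algebra is a finite set, so there is no curve to uniformize and no Galois action to compare with the one on $\cS^1$.
\item The natural input for $\cS^1$ would be the cohomology of a curve attached to an algebra split at $v$, such as a modular curve. The Lubin--Tate tower uniformizes only the supersingular part of that curve.
\end{itemize}

We avoid the geometry at $v$ by changing both algebras at an auxiliary prime $\ell$. This exchanges curves with finite sets and puts us in the situation of Theorem \ref{thm:scholze}. The old and new spaces can be compared modulo the ideal expressing the level raising congruence at $\ell$. If the Frobenius at $\ell$ tends to a complex conjugation, this ideal tends to zero in the whole Hecke algebra. In the limit, $\ell$ disappears from the statement.

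\subsection{Main results}

Fix an infinite place $\tau$ of $F$. Let $B$ be a quaternion algebra over $F$ that is split at $v$ and $\tau$ and ramified at the other infinite places, and let $X_K$ be its Shimura curves, compactified if $B=M_2(\Q)$. Let $\overline{B}$ be obtained by changing the invariants of $B$ at $v$ and $\tau$. Every totally definite algebra ramified at $v$ arises in this way. Let $L/\Q_p$ be a finite extension with ring of integers $\cO$ and residue field $k$, and set
\[
H(K^v):=\varinjlim_{K_v}H^1(X_{K_vK^v,\overline{F}},L/\cO),\qquad
\cA(K^v):=C^\infty\bigl(\overline{B}^\times\backslash(\overline{B}\otimes\BA_f)^\times/K^v,L/\cO\bigr).
\]
These are representations of $G_F\times\GL_2(F_v)$ and of $D^\times$, respectively. Let $\rhobar:G_F\to\GL_2(k)$ be continuous and semisimple. Throughout the paper we assume:
\begin{itemize}
\item[(Ih)] If $B\neq M_2(\Q)$, then $p>2$, the image of $\rhobar$ contains a conjugate of $\SL_2(\mathbb{F}_p)$, and $\sqrt5\notin F$ when $p=5$.
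\end{itemize}
This hypothesis is used only for Ihara's lemma, and it is empty in Serre's setting. Fix a complex conjugation $c\in G_F$.

\begin{theorem}\label{thm:A}
Suppose that $\rhobar$ is absolutely irreducible and that $\rhobar(c)$ is not scalar. Let $V$ be the universal deformation of $\rhobar$, over the ring $R$, and write the localization $H(K^v)_{\rhobar}$ as $V\otimes_R\Pi(K^v)$. Then there are isomorphisms of $R[G_v\times D^\times]$-modules
\[
\cS^1(\Pi(K^v))\simeq V\otimes_R\cA(K^v)_{\rhobar},
\]
compatible with change of $K^v$ and with the action of $(B\otimes_F\BA_{F,f}^v)^\times$.
\end{theorem}
\begin{proof}
The map is constructed in Theorem \ref{thm:limit}, and it is bijective by Corollary \ref{cor:integral}.
\end{proof}

The condition on $\rhobar(c)$ is automatic for modular $\rhobar$ when $p>2$. There is no condition on $F_v$ or on $\rhobar|_{G_v}$.

For a single eigenspace in characteristic zero, we need no residual hypothesis beyond (Ih). Let $\widehat{H}$ and $\widehat{\cA}$ be the Banach spaces obtained from $H(K^v)$ and $\cA(K^v)$ by applying $\Hom_\cO(L/\cO,-)[1/p]$. They are completed cohomology and the space of continuous $L$-valued automorphic forms. We write $[\rho]$ for the Hecke eigenspace of a Galois representation $\rho$. Call a two-dimensional representation of $G_v$ over a field \emph{exceptional} if its semisimplification over an algebraic closure is $\chi\oplus\chi\varepsilon^{-1}$, where $\varepsilon$ is the cyclotomic character.

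\begin{theorem}\label{thm:B}
Let $\rho:G_F\to\GL_2(L)$ be continuous, absolutely irreducible, odd and unramified almost everywhere, with residual representation $\rhobar$. Put $\Pi(\rho):=\Hom_{G_F}(\rho,\widehat{H}[\rho])$. There is a continuous $G_v\times D^\times$-equivariant injection
\[
\cS^1(\Pi(\rho))\hookrightarrow\rho\otimes_L\widehat{\cA}[\rho]
\]
with finite-dimensional cokernel. It is an isomorphism if $\rho|_{G_v}$ is not exceptional.

Likewise, let $\rhobar$ be as in Theorem \ref{thm:A}, with $\rhobar|_{G_v}$ not exceptional, and put $\Pi(\rhobar):=\Hom_{G_F}(\rhobar,H(K^v)[\rhobar])$. Then $\cS^1(\Pi(\rhobar))\simeq\rhobar\otimes_k\cA(K^v)[\rhobar]$. All these maps have the compatibilities of Theorem \ref{thm:A}.
\end{theorem}
\begin{proof}
This is Corollary \ref{cor:eigenspaces}.
\end{proof}

Now take $B=M_2(\Q)$. For a two-dimensional representation $r$ of $G_{\Q_p}$ over $L$ or $k$, let $\LL(r)$ be the representation of $\GL_2(\Q_p)$ given by the $p$-adic or mod $p$ local Langlands correspondence, normalized as in \cite{Eme11}. Enlarging the coefficients if necessary, choose an absolutely irreducible subrepresentation $r_0\subseteq r$ and put
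\[
\JL(r):=\Hom_{G_{\Q_p}}\bigl(r_0,\cS^1(\LL(r))\bigr).
\]
This is a purely local construction. We write $\rho_\fq$ for the restriction of $\rho$ to a decomposition group at $\fq$.

\begin{theorem}[Local-global compatibility for Serre's quaternionic forms]\label{thm:C}
Let $\overline{B}$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$, and let $\rho$ be as in Theorem \ref{thm:B}.
\begin{enumerate}[(a)]
\item Let $p$ be any prime, and suppose that $\rho_p$ is absolutely irreducible. Then
\[
\widehat{\cA}[\rho]\simeq\JL(\rho_p)\otimes_L\Hom_{\GL_2(\Q_p)}(\LL(\rho_p),\Pi(\rho)).
\]
\item Let $p\geq5$. Suppose that $\rhobar$ is absolutely irreducible and that $\rhobar_p^{\,\mathrm{ss}}$ is not a twist of $1\oplus1$ or $1\oplus\overline{\varepsilon}$. If $\rho$ is promodular, then as representations of $(\overline{B}\otimes\BA_f)^\times$,
\[
\varinjlim_{K^p}\widehat{\cA}[\rho]\simeq\JL(\rho_p)\otimes\sideset{}{'}\bigotimes_{\fq\neq p}\pi(\rho_\fq),\qquad
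\varinjlim_{K^p}\cA(K^p)[\rhobar]\simeq\JL(\rhobar_p)\otimes\sideset{}{'}\bigotimes_{\fq\neq p}\pi(\rhobar_\fq).
\]
Here $\pi(-)$ is the modified local Langlands correspondence used in \cite{Eme11}.
\end{enumerate}
\end{theorem}
\begin{proof}
We deduce this in \S\ref{sec:lgc} from Theorem \ref{thm:B} and local-global compatibility for modular curves.
\end{proof}

\begin{remark}
Our maps depend on a sequence of primes and an ultrafilter, and we do not claim that they are canonical. We do not treat globally reducible $\rho$, and we do not compute the cokernel in the exceptional case of Theorem \ref{thm:B}.
\end{remark}

\subsection{Relation to earlier work}

Chojecki and Knight \cite{CK17} compare the constructions of Knight and Scholze and prove local-global compatibility for Shimura curves ramified at $p$. The representations produced by $\cS^1$ are studied further in \cite{Pas22,DPS23,HW24} by means of Theorem \ref{thm:scholze}. For definite algebras ramified at $p$, Hu and Wang \cite{HW24} and Dotto and Le Hung \cite{DL26} compute the Gelfand--Kirillov dimension of mod $p$ eigenspaces under genericity hypotheses. To our knowledge, the eigenspaces in the definite case had not been identified with values of Scholze's functor.

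The geometry that we use at the auxiliary prime is that of Ribet's level lowering theorem \cite{Rib90} and its extensions by Jarvis \cite{Jar99} and Rajaei \cite{Raj01}. Propositions \ref{prop:second} and \ref{prop:first} are versions, for a whole Hecke module, of the isomorphisms behind the two reciprocity laws of Bertolini and Darmon \cite{BD05}. The surjectivity argument in Proposition \ref{prop:second} is Mazur's principle. Primes whose Frobenius approximates complex conjugation go back to Kolyvagin, and Thorne \cite{Tho16} uses them in deformation theory. Limits along ultrafilters appear in Scholze's patching \cite{Sch18}, and Sweeting \cite{Swe20} applies them to level raising primes. Lemma \ref{lem:torsion} follows the proof of \cite[Proposition 7.7]{Sch18}.

\subsection{Outline}

In \S2 we collect what we need about Hecke modules, integral models and Scholze's functor. In \S3 we prove two comparisons at an auxiliary prime, with error terms that are bounded independently of the prime. In \S4 we combine them with Theorem \ref{thm:scholze}, pass to the limit, and analyze the cokernel of the resulting map.

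\subsection{Notation and conventions}

Let $\varpi$ be a uniformizer of $\cO$. Frobenius elements are geometric and correspond to uniformizers under class field theory. We write $W_v$ for the Weil group of $F_v$, $a:W_v\to F_v^\times$ for the reciprocity map, and $D^1$ for the kernel of the reduced norm on $D^\times$. For an ideal $I$, the submodule of $M$ killed by $I$ is $M[I]$. Cohomology of curves is geometric \'etale cohomology, with coefficients in $L/\cO$ unless we indicate otherwise.

At a prime $\fq\nmid p$ where the algebra is split and the level is maximal, $T_\fq$ is the usual Hecke operator and $Z_\fq$ is the action of a central uniformizer. We normalize the canonical models, and compatibly the actions on the Lubin--Tate tower, so that the congruence relation on every curve is
\[
\Frob_\fq^2-T_\fq\Frob_\fq+N(\fq)Z_\fq=0.
\]
Other sign conventions change the statements by duals and twists.

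We write $B(x,y)$ for the algebra obtained by changing the invariants of $B$ at places $x$ and $y$, so that $\overline{B}=B(v,\tau)$. We identify the adelic points of these algebras away from the places where they differ. The level $K^v$ is usually omitted from the notation. Since we pass to the limit over levels at $v$, we may assume that all levels are \emph{neat}, meaning that the associated arithmetic groups are torsion-free modulo their central elements.

\section{Hecke modules and integral models}

\subsection{The Galois action}\label{sec:galois}

For a sufficiently large finite set of places $\Sigma$, let $R_\Sigma$ be the universal pseudodeformation ring of $\rhobar$ as a representation of $G_{F,\Sigma}$, in the sense of determinants \cite{Che14}. It is a complete noetherian local $\cO$-algebra. Put $R:=\varprojlim_\Sigma R_\Sigma$, and let $t,d:G_F\to R$ be the universal trace and determinant. If $\rhobar$ is absolutely irreducible, they come from a representation on $V=R^2$, the universal deformation \cite[Theorem 2.22]{Che14}.

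Consider $H^0$ or $H^1$ of a Shimura curve, or the functions on the Shimura set of a definite algebra, at finite level and with coefficients in $\cO$. This is a finite free $\cO$-module. After extending scalars to $\overline{L}$ it is a sum of Hecke eigenspaces, each with an associated Galois representation \cite{Car86b,Tay89}. Its localization at $\rhobar$ is therefore an $R_\Sigma$-module, with $\Sigma$ determined by the ramification of the algebra and the level. Here $t(\Frob_\fq)$ acts as $T_\fq$ and $d(\Frob_\fq)$ acts as $N(\fq)Z_\fq$. The center $\BA_{F,f}^\times$ acts through the character corresponding to $d\varepsilon$.

\emph{From now on, all Hecke modules are localized at $\rhobar$.} With coefficients in $L/\cO$ they are discrete $R$-modules. By the Chebotarev density theorem, any map between them that commutes with almost all $T_\fq$ and $Z_\fq$ is $R$-linear.

For $x,y\in G_F$, define
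\[
\delta(x,y):=d(xy)\bigl(t(xyx^{-1}y^{-1})-2\bigr)\in R.
\]
In a two-dimensional representation this becomes $-\det(xy-yx)$. Over an algebraically closed field, it vanishes exactly when $x$ and $y$ have a common eigenvector.

\begin{lemma}\label{lem:CH}
Let $M$ be $H^1$ of a Shimura curve, and let $x,y\in G_F$.
\begin{enumerate}[(a)]
\item The operator $(xy-yx)^2$ acts on $M$ as $\delta(x,y)$.
\item Let $I\subset R$ be an ideal, and let $\rho_I:G_F\to\GL_2(R/I)$ have trace $t$ and determinant $d$. Then $\rho_I(R[G_F])$ contains $\delta(x,y)^2M_2(R/I)$. If $e\in R[G_F]$ and $\rho_I(e)=0$, then $\delta(x,y)^2e$ kills $M[I]$.
\item The element $\delta(x,y)$ kills $H^0$ of any Shimura curve. It also kills the functions on a Shimura set that factor through the reduced norm.
\end{enumerate}
\end{lemma}
\begin{proof}
With coefficients in $\overline{L}$, the group $H^1$ is a direct sum of two-dimensional representations whose traces and determinants are given by $t$ and $d$. Since $M$ is obtained by tensoring a lattice in $H^1$ with $L/\cO$, every polynomial identity among $2\times2$ matrices, their traces and their determinants holds on $M$. Part (a) is the Cayley--Hamilton identity for the traceless matrix $xy-yx$.

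For (b), put $(b_1,b_2,b_3,b_4)=(1,x,y,xy)$. For $2\times2$ matrices $x,y$, the Gram matrix $(\tr(b_ib_j))$ has determinant $-\det(xy-yx)^2$. Let $(a_{ij})$ be the negative of its adjugate. For every $2\times 2$ matrix $e$ we have
\[
\det(xy-yx)^2\,e=\sum_{i,j}a_{ij}\tr(eb_j)\,b_i.
\]
Indeed, this is Cramer's rule when the $b_i$ form a basis, so it is a polynomial identity over $\Z$. Applying it in $M_2(R/I)$ proves the first claim. Applying it on $M$ proves the second, because $\rho_I(e)=0$ implies $t(eb_j)\in I$.

The modules in (c) come from lattices whose Hecke eigensystems correspond to sums of two characters. For these, every commutator has trace $2$.
\end{proof}

\subsection{Ihara's lemma}

Let $\ell\nmid p$ be a prime of $F$, of norm $q$, at which $B$ is split and $K$ is maximal. Write $X=X_K$, and let $X_0$ be the curve with Iwahori level at $\ell$. The two degeneracy maps give
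\[
\iota:H^1(X)^{\oplus2}\to H^1(X_0),\qquad \iota(x,y)=\pi_1^*x+\pi_2^*y.
\]

\begin{lemma}\label{lem:ihara}
The kernel of $\iota$ is killed by $\delta(g,g')$ for all $g,g'\in G_F$.
\end{lemma}
\begin{proof}
If $B\neq M_2(\Q)$, then under (Ih) the localized map with coefficients in $k$ is injective \cite[Theorem 1.1]{MS21}. That map is the restriction of $\iota$ to the $\varpi$-torsion, so $\iota$ is injective.

For $B=M_2(\Q)$ we use the classical argument (compare \cite{Rib84}). The group $H^1(X_K)$ injects into $H^1(Y_K)$, where $Y_K$ is the open modular curve. On each connected component, an element of $\ker\iota$ defines a homomorphism to $L/\cO$ from the amalgam of the two arithmetic groups along their Iwahori subgroup. This amalgam is a finitely generated $\{\ell\}$-arithmetic congruence subgroup of $\SL_2(\Q)$. By the congruence subgroup property \cite{Ser70}, the homomorphism vanishes on a congruence subgroup. Thus both classes vanish on $Y_{K'}$ for some open normal subgroup $K'\subset K$. By the Hochschild--Serre sequence they lie in $H^1(K/K',H^0(Y_{K'}))$, compatibly with almost all Hecke operators. Now apply Lemma \ref{lem:CH}(c).
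\end{proof}

\subsection{Reduction at an auxiliary prime}\label{sec:reduction}

Let $\mathcal{X}$ be a proper regular semistable curve over $\cO_{F_\ell}$, and consider the dual graph of its geometric special fiber $\mathcal{X}_{\overline{s}}$. Let $C^0$ be the module of $L/\cO$-valued functions on vertices, and $C^1$ the module of alternating functions on oriented edges. Let $\partial:C^0\to C^1$ be the coboundary and $\partial^*:C^1\to C^0$ its transpose. Put
\[
W:=\coker\partial,\qquad W':=\ker\partial^*,
\]
and let $\mu:W'\to W$ be induced by the identity of $C^1$. Then
\begin{equation}\label{eq:kermu}
\ker\mu=\partial(\ker\partial^*\partial).
\end{equation}
Normalization and vanishing cycles \cite[Expos\'es IX, XV]{SGA7} give exact sequences
\begin{gather}
0\to W\to H^1(\mathcal{X}_{\overline{s}})\to H^1(\widetilde{\mathcal{X}}_{\overline{s}})\to0,\label{eq:norm}\\
0\to H^1(\mathcal{X}_{\overline{s}})\to H^1(\mathcal{X}_{\overline{\eta}})\xrightarrow{\ r\ }W'(-1)\to0.\label{eq:van}
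\end{gather}
We fix a trivialization of the Tate twist. By the Picard--Lefschetz formula, a suitable element $\sigma_\ell$ of inertia acts as $1+\mu r$.

We apply this to two curves. The algebras $B(\ell,\tau)$ and $B(v,\ell)$ are ramified at $\ell$, and we always give them maximal level there. For both, $w$ denotes the action of a uniformizer of the division algebra at $\ell$. Thus $w^2$ is the action of a central uniformizer. The descriptions below are compatible with change of level and with the adelic group away from $\ell$, including its factor at $v$.

\begin{theorem}[\cite{DR73,Car86a,Jar99}]\label{thm:DR}
The curve $X$ has a smooth model over $\cO_{F_\ell}$, and $X_0$ has a regular semistable model. There is an Atkin--Lehner automorphism $\omega$ of $X_0$, defined over $F$ and extending to the model, such that $\pi_2=\pi_1\omega$ and $\omega^2$ acts as $Z_\ell^{\pm1}$.

The normalization of the special fiber of $X_0$ consists of two copies of the special fiber of $X$. They are embedded by maps $i_1$ and $i_2=\omega i_1$ satisfying $\pi_1i_1=\mathrm{id}$ and $\pi_2i_1=\Fr$, where $\Fr$ is the $q$-power Frobenius. Every node lies on both copies. The geometric nodes form the Shimura set of $B(\ell,\tau)$, and Frobenius acts on them as an odd power of $w$.
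\end{theorem}

\begin{theorem}[\v{C}erednik--Drinfeld; \cite{BC91,Var98}, see also \cite{Raj01}]\label{thm:CD}
The Shimura curve of $B(v,\ell)$ has a regular semistable model over $\cO_{F_\ell}$. The geometric components of its special fiber are rational, and its dual graph is
\[
\overline{B}^\times\backslash\bigl(\mathcal{T}\times\Z\times(\overline{B}\otimes_F\BA_{F,f}^\ell)^\times/K^\ell\bigr).
\]
Here $\mathcal{T}$ is the tree of $\GL_2(F_\ell)$, and $\GL_2(F_\ell)$ translates $\Z$ through the valuation of the determinant. The operator $w$ translates $\Z$ by $\pm1$, and Frobenius acts on the graph as an odd power of $w$.
\end{theorem}

We now have four modules, each a direct limit over the level at $v$. The letter $H$ denotes the cohomology of a curve, and $\cA$ denotes functions on a Shimura set.
\begin{center}
\begin{tabular}{|c||c|c|}
\hline & action of $\GL_2(F_v)$ & action of $D^\times$\\
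\hline\hline split at $\ell$ & $H$, for $B$ & $\cA$, for $B(v,\tau)$\\
\hline ramified at $\ell$ & $\cA_\ell$, for $B(\ell,\tau)$ & $H_\ell$, for $B(v,\ell)$\\
\hline
\end{tabular}
\end{center}
All four are admissible \cite{Eme06}: the elements fixed by a given open subgroup at $v$ and killed by a given power of $\varpi$ form a finite set.

\subsection{Scholze's functor}

The functor $\pi\mapsto\mathcal{F}_\pi$ is exact, and the geometric stalks of $\mathcal{F}_\pi$ are $\pi$ \cite[Proposition 3.1]{Sch18}. So the $\cS^i$ have long exact sequences. They commute with filtered colimits, since $\mathbb{P}^1$ is quasicompact and quasiseparated.

\begin{theorem}[{\cite[Theorem 4.4, Proposition 4.7]{Sch18}}]\label{thm:functor}
Let $\pi$ be an admissible smooth representation of $\GL_2(F_v)$ on a torsion $\cO$-module.
\begin{enumerate}[(a)]
\item Each $\cS^i(\pi)$ is an admissible smooth representation of $D^\times$.
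\item We have $\cS^0(\pi)=\cS^0(\pi^{\SL_2(F_v)})$. The group $W_v\times D^\times$ acts on this module through the map $(\sigma,h)\mapsto a(\sigma)\Nrd(h)\in F_v^\times$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:scholze} gives an $R[w]$-linear isomorphism $\cS^1(\cA_\ell)\simeq H_\ell$. For an admissible unitary Banach representation $P$ with unit ball $P^\circ$, we follow \cite{Pas22} and put
\[
\cS^1(P):=\Hom_\cO\bigl(L/\cO,\cS^1(P/P^\circ)\bigr)[1/p].
\]

\section{Level raising near complex conjugation}

\subsection{Setup}\label{sec:setup}

We treat three cases together. In each we have a quotient $\Lambda=R/\fa$ and a representation $\rho$ of $G_F$ on $V=\Lambda^2$ with trace $t$ and determinant $d$.
\begin{enumerate}[(i)]
\item $\rhobar$ is as in Theorem \ref{thm:A}, $\Lambda=R$, and $\rho$ is the universal deformation.
\item $\rhobar$ is as in Theorem \ref{thm:A}, $\Lambda=k$, and $\rho=\rhobar$.
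\item $\Lambda=\cO$, and $V$ is a lattice in the representation $\rho$ of Theorem \ref{thm:B}.
\end{enumerate}
Over $\overline{k}$ in the first two cases, and over $\overline{L}$ in the third, $c$ has at most two eigenlines. Their stabilizers are proper subgroups of $G_F$, so some $g\in G_F$ lies in neither. Fix such a $g$ and put
\[
\delta:=\delta(c,g).
\]
In cases (i) and (ii), $\delta$ is a unit of $R$. In case (iii), its image in $\cO$ is nonzero. In every case $\Lambda':=\Lambda[1/\delta]$ is a local ring containing $\Lambda$, and $\rho(c)$ is not scalar over its residue field. Hence $V':=V\otimes_\Lambda\Lambda'$ has a basis whose two elements are exchanged by $c$. In particular, $t(c)=0$ and $d(c)=-1$ in $\Lambda$.

\begin{definition}
Let $I\supseteq\fa$ be an open ideal of $R$, and let $\rho_I$ be the reduction of $\rho$ modulo $I$. A prime $\ell\nmid p$ at which $B$ splits is \emph{$I$-admissible} if $\rho_I$ is unramified at $\ell$, $q\equiv-1\pmod I$, and $\rho_I(\Frob_\ell)$ is conjugate to $\rho_I(c)$.
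\end{definition}

There are infinitely many such primes, by the Chebotarev density theorem. Given one, we choose a decomposition group and a Frobenius lift $\phi$ in it with $\rho_I(\phi)=\rho_I(c)$. We consider only levels $K^v$ that are maximal at $\ell$. The following facts will be used repeatedly.
\begin{itemize}
\item We have $\delta(\phi,g)\equiv\delta\pmod I$.
\item The operator $T_\ell$ kills $\cA[I]$. A central uniformizer at $\ell$ acts trivially on the $I$-torsion of each of our modules, since $d(\phi)/q\equiv1\pmod I$.
\item If $M$ is $H^1$ of a Shimura curve, then $\delta^2(\phi-c)$ and $\delta^2(\sigma_\ell-1)$ kill $M[I]$, by Lemma \ref{lem:CH}(b).
\end{itemize}
Let $J$ be the ideal $(I,w-1)$ of $R[w]$, and let $H^+:=H^{c=1}$.

A map is called \emph{natural} if it is $R$-linear and commutes with the group at $v$, with enlarging $I$, and with the maps between levels given by the adelic group away from $v$ and $\ell$.

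\begin{definition}
A natural map is a \emph{$\delta$-isomorphism} if its kernel and cokernel are killed by $\delta^N$, for some $N$ independent of $I$, $\ell$ and $K^v$.
\end{definition}

In cases (i) and (ii) this just means an isomorphism. In general, given such a map $f$, define $f'(y):=\delta^Nx$, where $x$ is any element with $f(x)=\delta^Ny$. The map $f'$ is well-defined and natural, it commutes with every operator that commutes with $f$, and both $ff'$ and $f'f$ equal $\delta^{2N}$. So $\delta$-isomorphisms can be reversed and composed. They are also preserved by $R$-linear functors, such as $(-)[I]$ and $\cS^1$.

\subsection{The comparison for $\GL_2(F_v)$}

\begin{proposition}\label{prop:second}
There is a $\delta$-isomorphism $H^+[I]\to\cA_\ell[J]$.
\end{proposition}
\begin{proof}
Apply \S\ref{sec:reduction} to $X_0$ and pass to the limit over $K_v$. Write $H_0^s\subseteq H_0$ for the resulting cohomology of the special and generic fibers. Orienting each edge from the first copy of $X$ to the second identifies $C^1$ with $\cA_\ell$. The module $C^0$ is a limit of modules $H^0(X)^{\oplus2}$, so it is killed by $\delta$. This has two consequences.

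First, $\cA_\ell\to W$ is a $\delta$-isomorphism. On $\cA_\ell[I]$ we have $w^2=1$, and hence $\phi=w$. It is therefore enough to construct a $\delta$-isomorphism $H^+[I]\to W[I]^{\phi=1}$. Second, $\delta$ kills $\ker\mu$ by \eqref{eq:kermu}. So if $x\in H_0$ is fixed by $\sigma_\ell$, then $\delta x\in H_0^s$.

By Theorem \ref{thm:DR}, the composite of $\iota:H^{\oplus2}\to H_0^s$ with the projection $H_0^s\to H^{\oplus2}$ of \eqref{eq:norm} is
\[
\Theta(x,y)=(x+\phi y,\ \phi x+Z_\ell^{\pm1}y).
\]
At each finite level, $Z_\ell$ has finite order, while the eigenvalues of $\phi^2$ have complex absolute value $q$. Thus $\Theta$ is invertible with coefficients in $L$, and it is surjective with coefficients in $L/\cO$. It follows that
\begin{equation}\label{eq:old}
H_0^s=W+\iota(H^{\oplus2}).
\end{equation}
For a node $n$ we have $\pi_1\omega(n)=\pi_2(n)=\Fr\pi_1(n)$. Since $\pi_1$ is injective on nodes, $\omega(n)=\Fr(n)$. But $\omega$ exchanges the two copies of $X$, whereas $\Fr$ preserves them. Therefore
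\begin{equation}\label{eq:AL}
\phi=-\omega^*\quad\text{on }W.
\end{equation}

For $y\in H^+[I]$, the element $\delta^2y$ is fixed by $\phi$ and $Z_\ell$. So $\Theta(-\delta^2y,\delta^2y)=0$, and
\[
\beta(y):=\delta^2\iota(-y,y)
\]
defines a natural map $\beta:H^+[I]\to W[I]^{\phi=1}$. Its kernel is killed by $\delta^3$, by Lemma \ref{lem:ihara}.

To bound the cokernel, let $M:=\delta^3(H_0[I])$. This is a $G_F$-stable submodule of $H_0$. It lies in $H_0^s$, because $\delta^2(H_0[I])$ is fixed by $\sigma_\ell$. Let $\overline{M}$ be its image in $H_0/\iota(H^{\oplus2})$, a quotient on which $G_F$ and $\omega^*$ act and commute. By \eqref{eq:old} and \eqref{eq:AL}, we have $\phi=-\omega^*$ on $\overline{M}$. Hence $\phi$ commutes with $g$ on $\overline{M}$. Lemma \ref{lem:CH}(a) now shows that $\delta\overline{M}=0$.

Let $z\in W[I]^{\phi=1}$. By the previous paragraph, $\delta^4z=\iota(x,y)$ for some $x,y\in H$. As $z\in W$, we have $\Theta(x,y)=0$, so $x=-\phi y$. Both $I$ and $\phi-1$ send $(x,y)$ into $\ker\iota$. By Lemma \ref{lem:ihara}, $\delta y$ lies in $H[I]$ and is fixed by $\phi$. Consequently $\delta x=-\delta y$ and $\delta^3y\in H^+[I]$. We conclude that
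\[
\beta(\delta^3y)=\delta^5\iota(x,y)=\delta^9z.\qedhere
\]
\end{proof}

\subsection{The comparison for $D^\times$}

In this subsection, the notation of \S\ref{sec:reduction} refers to the curve of Theorem \ref{thm:CD}, in the limit over levels at $v$. Its components are rational, so \eqref{eq:norm} and \eqref{eq:van} give
\[
0\to W\to H_\ell\xrightarrow{\ r\ }W'\to0.
\]
There is an odd power $u$ of $w$ such that $\phi=u$ on $W$ and $r\phi=qu\,r$. The operator $u$ acts on all of $H_\ell$ and commutes with $G_F$.

\begin{lemma}\label{lem:psi}
The map $\Psi(x):=(r(x),r(gx))$ is a $\delta$-isomorphism $H_\ell[J]\to W'[J]^{\oplus2}$.
\end{lemma}
\begin{proof}
We first consider $\Psi:H_\ell\to W'^{\oplus2}$. If $\Psi(x)=0$, then $x$ and $gx$ both lie in $W$, so $\phi gx=ugx=g\phi x$. By Lemma \ref{lem:CH}(a), $\delta(\phi,g)x=0$.

For any $y\in H_\ell$ we have
\[
\Psi\bigl((\phi-qu)y\bigr)=\bigl(0,\ r((g\phi-\phi g)y)\bigr).
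\]
Taking $y$ in the image of $g\phi-\phi g$ shows that the image of $\Psi$ contains $0\oplus\delta(\phi,g)W'$. Since $r$ is surjective, $\delta(\phi,g)$ kills the cokernel of $\Psi$.

As in \S\ref{sec:setup}, there is then an $R[w]$-linear map in the opposite direction whose composites with $\Psi$ are $\delta(\phi,g)^2$. On $J$-torsion this scalar acts as $\delta^2$.
\end{proof}

\begin{lemma}\label{lem:component}
There is a $\delta$-isomorphism $\cA[I]\to W'[J]$.
\end{lemma}
\begin{proof}
The group $\GL_2(F_\ell)$ has two orbits on the vertices of $\mathcal{T}\times\Z$. Each has stabilizer $\GL_2(\cO_{F_\ell})$, and $w$ exchanges them. Thus $C^0=\cA\oplus w\cA$. Since $w^2=1$ on $C^0[I]$, projection to the first summand gives $C^0[J]\simeq\cA[I]$.

The operator $\partial^*\partial$ is $q+1$ minus the adjacency operator, and the adjacency operator is $T_\ell$ times an odd power of $w$. Both $q+1$ and $T_\ell$ kill $\cA[I]$. Hence $C^0[J]=(\ker\partial^*\partial)[J]$. By \eqref{eq:kermu}, the map $\partial:\ker\partial^*\partial\to\ker\mu$ is surjective. Its kernel is $H^0$ of the curve, which is killed by $\delta$. We obtain a $\delta$-isomorphism $\cA[I]\to(\ker\mu)[J]$.

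It remains to show that a fixed power of $\delta$ kills $\mu(W'[J])$. Let $y\in W'[J]$. By the proof of Lemma \ref{lem:psi}, $\delta^2y=r(x)$ for some $x\in H_\ell[J]$. Then $\delta^4\mu(y)=\delta^2(\sigma_\ell-1)x=0$.
\end{proof}

\begin{proposition}\label{prop:first}
There is a $G_F$-equivariant $\delta$-isomorphism $H_\ell[J]\to V\otimes_\Lambda\cA[I]$, where $G_F$ acts on the target through $V$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:component}, we may replace $\cA[I]$ by $W'[J]$. The module $V'/(c+1)V'$ is free of rank one over the local ring $\Lambda'$. Choose a basis $e_1,e_2$ of $V$ such that $e_1$ generates this quotient, and let $\lambda:V'\to\Lambda'$ be the quotient map with $\lambda(e_1)=1$. By Lemma \ref{lem:CH}(b), there are $\eta_1,\eta_2\in\Lambda[G_F]$ with $\rho(\eta_i)=\delta^2E_{1i}$, where the $E_{ij}$ are the matrix units. These choices do not depend on $I$ or $\ell$. Define
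\[
\theta:H_\ell[J]\to V\otimes_\Lambda W'[J],\qquad\theta(x):=\delta^2\sum_{i=1}^2e_i\otimes r(\eta_ix).
\]
For $\sigma\in G_F$, the element $\eta_i\sigma-\sum_j\rho(\sigma)_{ij}\eta_j$ lies in the kernel of $\rho$. By Lemma \ref{lem:CH}(b), it kills $H_\ell[J]$ after multiplication by $\delta^2$. Hence $\theta$ is $G_F$-equivariant.

We compare $\theta$ with $\Psi$. On $H_\ell[J]$ we have $r\phi=qu\,r=-r$, so $\delta^2r\circ(c+1)=0$. Suppose that $e\in\Lambda[G_F]$ satisfies $\lambda\rho(e)=0$. Then $\rho(e)\in(\rho(c)+1)\End(V')$. Since $\Lambda'[G_F]$ surjects onto $\End(V')$, there are $n\geq0$ and $e'\in\Lambda[G_F]$ such that $\delta^ne-(c+1)e'$ lies in the kernel of $\rho$. It follows that
\begin{equation}\label{eq:vanish}
\delta^{n+2}\,r\circ e=0\quad\text{on }H_\ell[J],
\end{equation}
where $n$ depends only on $e$.

The forms $\lambda$ and $\lambda\rho(g)$ are a basis of the dual of $V'$. Otherwise $c$ and $g$ would both preserve the kernel of $\lambda$ over the residue field of $\Lambda'$, although $\delta$ is nonzero there. The forms $\lambda\rho(\eta_i)=\delta^2e_i^*$ are a second basis. So there are $m\geq0$ and a matrix $(m_{ij})\in M_2(\Lambda)\cap\GL_2(\Lambda')$ with
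\[
\lambda\rho(\delta^m\eta_i-m_{i1}-m_{i2}g)=0\qquad(i=1,2).
\]
By \eqref{eq:vanish}, the maps $\theta$ and $(m_{ij})\circ\Psi$ agree after each is multiplied by a fixed power of $\delta$. The second is a $\delta$-isomorphism by Lemma \ref{lem:psi}, and hence so is $\theta$.
\end{proof}

\section{The comparison map and its cokernel}

\subsection{Applying Scholze's functor}

Let $\fb\subset R[W_v\times D^\times]$ be the set consisting of the elements
\[
h-1,\qquad\sigma\sigma'-\sigma'\sigma,\qquad\sigma^2-d(\sigma)\varepsilon(\sigma)\qquad(h\in D^1,\ \sigma,\sigma'\in W_v).
\]

\begin{lemma}\label{lem:torsion}
The kernel of the natural map $\cS^1(\cA_\ell[J])\to H_\ell[J]$ is killed by $\delta$. Its cokernel is killed by $\fb$.
\end{lemma}
\begin{proof}
The ring $R$ acts on $\cA_\ell$ through a noetherian quotient $R_\Sigma$. A finite set of generators for the image of $J$ in $R_\Sigma[w]$ gives exact sequences of admissible representations
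\[
0\to\cA_\ell[J]\to\cA_\ell\to Q_1\to0,\qquad0\to Q_1\to\cA_\ell^{\oplus s}\to Q_2\to0.
\]
The kernel in question is a quotient of $\cS^0(Q_1)$, which is contained in $\cS^0(\cA_\ell)^{\oplus s}$. By strong approximation, an $\SL_2(F_v)$-invariant element of $\cA_\ell$ factors through the reduced norm. The first claim follows from Theorem \ref{thm:functor}(b) and Lemma \ref{lem:CH}(c).

The module $H_\ell[J]$ is the kernel of the composite $\cS^1(\cA_\ell)\to\cS^1(Q_1)\to\cS^1(\cA_\ell)^{\oplus s}$. So our cokernel embeds into the kernel of the second arrow, and is a subquotient of $\cS^0(Q_2)$. By Theorem \ref{thm:functor}(b), $D^1$ acts trivially on it, $W_v$ acts through an abelian quotient, and $\sigma^2$ acts as the central element $a(\sigma)\in D^\times$. This central element acts on $H_\ell$ as $d(\sigma)\varepsilon(\sigma)$, by \S\ref{sec:galois}.
\end{proof}

\begin{corollary}\label{cor:finite}
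There is an integer $N$ with the following property. For every open $I\supseteq\fa$ and every $I$-admissible $\ell$, there is a natural $G_v$-equivariant map
\[
\alpha_{I,\ell}:\cS^1(H^+[I])\to V\otimes_\Lambda\cA[I]
\]
whose kernel is killed by $\delta^N$ and whose cokernel is killed by $\delta^N\fb$.
\end{corollary}
\begin{proof}
Take the composite
\[
\cS^1(H^+[I])\to\cS^1(\cA_\ell[J])\to H_\ell[J]\to V\otimes_\Lambda\cA[I]
\]
of the maps from Proposition \ref{prop:second}, Lemma \ref{lem:torsion} and Proposition \ref{prop:first}.
\end{proof}

\subsection{Passage to the limit}

Neither the source nor the target of $\alpha_{I,\ell}$ involves $\ell$, so we can let $\ell$ vary.

\begin{theorem}\label{thm:limit}
In each case of \S\ref{sec:setup}, there are $\Lambda[G_v\times D^\times]$-linear maps
\[
\alpha:\cS^1(H^+[\fa])\to V\otimes_\Lambda\cA[\fa],
\]
compatible with change of $K^v$ and with the action of $(B\otimes_F\BA_{F,f}^v)^\times$. The kernel of $\alpha$ is killed by $\delta^N$, and its cokernel is killed by $\delta^{2N}\fb$.
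\end{theorem}
\begin{proof}
The ring $R$ has a countable basis of open ideals. Choose $I_1\supseteq I_2\supseteq\cdots$ cofinal among the open ideals containing $\fa$. Choose distinct primes $\ell_n$ with $\ell_n$ being $I_n$-admissible, and a nonprincipal ultrafilter $\mathfrak{U}$ on the positive integers. Fix $K^v$ and $m$, and put
\[
P_m:=\cS^1(H^+[I_m]),\qquad P'_m:=V\otimes_\Lambda\cA[I_m].
\]
For almost all $n$, Corollary \ref{cor:finite} gives a map $\alpha_{m,n}:=\alpha_{I_m,\ell_n}:P_m\to P'_m$. Both modules are admissible and killed by a power of $\varpi$, so their invariants under any open subgroup $U\subset D^\times$ are finite.

If $x\in P_m$ is fixed by $U$, then every $\alpha_{m,n}(x)$ lies in the finite set $(P'_m)^U$. Exactly one value is taken on a set of indices belonging to $\mathfrak{U}$, and we call it $\alpha_m(x)$. The map $\alpha_m$ is linear and equivariant, since each identity to be checked involves finitely many elements. If $\alpha_m(x)=0$, then $\alpha_{m,n}(x)=0$ for some $n$, so $\delta^Nx=0$.

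Let $b\in\fb$ and $y\in\delta^NbP'_m$, and choose $U$ fixing $y$. For almost all $n$ we can write $y=\alpha_{m,n}(x_n)$. For $h\in U$ the element $(h-1)x_n$ lies in the kernel of $\alpha_{m,n}$, so $\delta^Nx_n$ lies in the finite set $P_m^U$. It therefore takes a constant value $x$ on a set in $\mathfrak{U}$, and $\alpha_m(x)=\delta^Ny$. Thus $\delta^{2N}\fb$ kills the cokernel of $\alpha_m$.

By naturality the $\alpha_m$ are compatible as $m$ grows. Since $\cS^1$ commutes with filtered colimits, their direct limit is a map $\alpha$ with the stated bounds. Finally, consider two levels and an adelic element inducing a map between them. For almost all $n$, both levels are the standard maximal subgroup at $\ell_n$ and the element has its $\ell_n$-component in that subgroup. For such $n$ the map between levels commutes with $\alpha_{m,n}$, so it commutes with $\alpha$.
\end{proof}

\subsection{Vanishing of the cokernel}

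\begin{lemma}\label{lem:coinvariants}
The module $\cA$ has no nonzero quotient on which $D^1$ acts trivially.
\end{lemma}
\begin{proof}
The module $\cA$ is a direct summand of $C^\infty(Y,L/\cO)$, where $Y$ is the profinite set
\[
Y:=\varprojlim_U\overline{B}^\times\backslash(\overline{B}\otimes\BA_f)^\times/UK^v.
\]
Choose an open pro-$p$ subgroup $U\subset D^\times$ with $-1\notin U$ and $UK^v$ neat, and put $U^1:=U\cap D^1$. The arithmetic groups of level $UK^v$ are finite modulo $F^\times$, so by neatness they lie in $F^\times$. Hence if $h\in U^1$ fixes a point of $Y$, then $h\in F_v^\times U'$ for every open subgroup $U'\subseteq U$. So $h$ is central of norm one, and $h=1$.

Thus $U^1$ acts freely on $Y$, and $Y\simeq U^1\times Y_0$ for a profinite set $Y_0$. The $U^1$-coinvariants of $C^\infty(U^1,\Z)$ are $\Z[1/p]$, because $U^1$ is an infinite pro-$p$ group. Those of $C^\infty(Y,L/\cO)$ are therefore $\Z[1/p]\otimes C^\infty(Y_0,L/\cO)=0$.
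\end{proof}

\begin{corollary}\label{cor:integral}
In case (i), $\alpha$ is an isomorphism $\cS^1(\Pi)\simeq V\otimes_R\cA$.
\end{corollary}
\begin{proof}
Here $\fa=0$ and $\delta$ is a unit. By Lemma \ref{lem:CH}(b), $R[G_F]$ acts on $H$ through its quotient $\End_R(V)$. So $H=V\otimes_R\Pi$ by Morita theory, and $H^+\simeq\Pi$ because $c$ exchanges two basis vectors of $V$. By Theorem \ref{thm:limit}, $\alpha$ is injective and $D^1$ acts trivially on its cokernel. That cokernel is a quotient of $\cA^{\oplus2}$, so it vanishes by Lemma \ref{lem:coinvariants}.
\end{proof}

\begin{lemma}\label{lem:exceptional}
In cases (ii) and (iii), if $\rho|_{G_v}$ is not exceptional, then a nonzero element of $\Lambda$ kills the cokernel of $\alpha$.
\end{lemma}
\begin{proof}
The cokernel is a module over the image $E$ of $\Lambda[W_v]$ in $\End(V)$. Let $\kappa$ be the fraction field of $\Lambda$. Since $\delta$ is nonzero in $\Lambda$, it suffices to show that the elements $\sigma\sigma'-\sigma'\sigma$ and $\sigma^2-d(\sigma)\varepsilon(\sigma)$ generate $E\otimes_\Lambda\kappa$ as a two-sided ideal.

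If not, the quotient is a nonzero commutative finite-dimensional algebra, so it has a character $\chi$ with values in $\overline{\kappa}$. As $E$ acts faithfully on $V$, the character $\chi$ is a constituent of $V\otimes\overline{\kappa}$. It satisfies $\chi^2=\varepsilon\det\rho$, so the other constituent is $\chi\varepsilon^{-1}$. This means that $\rho|_{G_v}$ is exceptional.
\end{proof}

\begin{corollary}\label{cor:eigenspaces}
In cases (ii) and (iii), $\alpha$ induces maps with the properties stated in Theorem \ref{thm:B}.
\end{corollary}
\begin{proof}
In case (ii), $H^+[\fa]\simeq\Pi(\rhobar)$, and $\alpha$ is bijective by Theorem \ref{thm:limit} and Lemma \ref{lem:exceptional}.

In case (iii), write $T:=\Hom_\cO(L/\cO,-)[1/p]$. Lemma \ref{lem:CH}(b) shows that $\widehat{H}[\rho]=\rho\otimes\Pi(\rho)$, so $T(H^+[\fa])\simeq\Pi(\rho)$. The Pontryagin dual of $H^+[\fa]$ is finitely generated over a noetherian Iwasawa algebra, so its $\varpi$-power torsion has bounded exponent. Dually, the maximal divisible submodule $\Pi(\rho)/\Pi(\rho)^\circ$ of $H^+[\fa]$ has a quotient of bounded exponent. Therefore $T(\cS^1(H^+[\fa]))=\cS^1(\Pi(\rho))$, and we obtain
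\[
T(\alpha):\cS^1(\Pi(\rho))\to\rho\otimes_L\widehat{\cA}[\rho].
\]
This map is injective, since $\ker\alpha$ has bounded exponent. It is bijective when $\rho|_{G_v}$ is not exceptional, by Lemma \ref{lem:exceptional}.

In general, for $h\in D^1$, the rule $y\mapsto\delta^N\alpha^{-1}(\delta^{2N}(h-1)y)$ is a well-defined $\cO$-linear map whose composite with $\alpha$ is $\delta^{3N}(h-1)$. Applying $T$ shows that $D^1$ acts trivially on the cokernel of $T(\alpha)$. This cokernel is an admissible Banach representation with a central character. Since $F_v^\times D^1$ is open in $D^\times$, it is finite-dimensional.
\end{proof}

\subsection{Local-global compatibility}\label{sec:lgc}

Let $B=M_2(\Q)$. We use the following results on modular curves.

\begin{theorem}\label{thm:GL2}~
\begin{enumerate}[(a)]
\item \textup{(\cite[\S6.3]{Pan22}, with \cite{PT21} for small primes.)} If $\rho$ and $\rho_p$ are absolutely irreducible, then $\Pi(\rho)$ is a finite direct sum of copies of the absolutely irreducible representation $\LL(\rho_p)$.
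\item \textup{(\cite[Theorems 1.2.1 and 1.2.6]{Eme11}.)} Under the hypotheses of Theorem \ref{thm:C}(b), there is a $\GL_2(\BA_f)$-equivariant isomorphism
\[
\varinjlim_{K^p}\Pi(\rho)\simeq\LL(\rho_p)\otimes\sideset{}{'}\bigotimes_{\fq\neq p}\pi(\rho_\fq),
\]
and likewise for $\rhobar$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:GL2}, at each level $K^p$ we have $\Pi(\rho)=\LL(\rho_p)\otimes M(K^p)$, where $M(K^p)$ is finite-dimensional. In part (a), $M(K^p)=\Hom_{\GL_2(\Q_p)}(\LL(\rho_p),\Pi(\rho))$. In part (b), it is the space of $K^p$-invariants in $\bigotimes'\pi(\rho_\fq)$. In both parts $\rho_p$ is not exceptional, so Theorem \ref{thm:B} gives
\[
\cS^1(\LL(\rho_p))\otimes M(K^p)\simeq\rho_p\otimes\widehat{\cA}[\rho].
\]
The representation $\rho_p$ is either absolutely irreducible or has two distinct characters as constituents. So $\Hom_{G_{\Q_p}}(r_0,\rho_p)$ is one-dimensional, and applying $\Hom_{G_{\Q_p}}(r_0,-)$ yields
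\[
\JL(\rho_p)\otimes M(K^p)\simeq\widehat{\cA}[\rho].
\]
This proves (a). These isomorphisms are compatible with the action of $\GL_2(\BA_f^p)$, so their limit over $K^p$ is the first isomorphism in (b). The same argument with $\rhobar$ in place of $\rho$ gives the second.
\end{proof}

\end{document}
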